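\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Qt}{\mathbb{Q}^{\rm tr}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\begin{document}
\title{On the Theory of $\C(t)$\\ and the Inverse Galois Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
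\maketitle

\begin{abstract}
We show that $\C(t)$, like every function field in one variable over an algebraically closed field of characteristic $0$, effectively interprets the inverse system of the Galois groups of all totally real Galois number fields. In particular, from a finite group $G$ one can compute a sentence in the language of rings that holds in $\C(t)$ exactly when $G$ is the Galois group of a totally real extension of $\Q$. The inverse Galois problem over $\Q$ has a positive answer if and only if all these sentences hold. Whether $\C(t)$ is decidable remains open.
\end{abstract}

Call a structure $\mathcal M$, possibly with infinitely many sorts, {\em effectively interpretable} in a field $K$ of characteristic $0$ if two things hold. First, $\mathcal M$ is interpretable in $K$ with parameters algebraic over $\Q$, by formulas that can be computed for each sort and relation. Second, there is a computable map $\sigma\mapsto\sigma^*$ from sentences about $\mathcal M$ to parameter-free sentences in the language of rings such that $\mathcal M\models\sigma$ if and only if $K\models\sigma^*$. A decision procedure for $K$ then gives one for $\mathcal M$.

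Koenigsmann \cite[Conjecture 3]{K}, extending a question of Malcev, conjectured that every finitely generated non-algebraic extension of any field is undecidable, and singled out $\C(t)$ among the open cases. This field offers no visible arithmetic. Its constants are algebraically closed, its Brauer group vanishes, and its absolute Galois group is free. We show that it nevertheless contains a large part of the Galois theory of $\Q$.

Throughout, $k$ is an algebraically closed field of characteristic $0$ and $K/k$ is a function field in one variable. Let $\Qt\subseteq\R$ be the field of totally real numbers. Let $\cN$ be the structure whose $n$-th sort consists of the subfields of $\Qt$ of degree $n$ over $\Q$, with inclusion as the only relation. Distinct conjugate fields are distinct elements of $\cN$.

\begin{theorem}\label{T1}
The lattice $\cN$ of totally real number fields is effectively interpretable in $K$. The interpreting formulas depend only on the genus of $K$.
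\end{theorem}

One can go on to recover the Galois groups themselves. The natural language for a profinite group is that of its {\em complete system}, due to Cherlin, van den Dries and Macintyre \cite{CDM} (see also \cite{Ch}). For $\Gal(\Qt/\Q)$ this is the following structure $\cS$. Its $n$-th sort consists of the pairs $(M,g)$ where $M\subseteq\Qt$ is Galois over $\Q$ of degree at most $n$ and $g\in\Gal(M/\Q)$. Its relations are inclusion of the fields, restriction of automorphisms, and multiplication in each $\Gal(M/\Q)$.

\begin{theorem}\label{T2}
The complete system $\cS$ of $\Gal(\Qt/\Q)$ is effectively interpretable in $K$.
\end{theorem}

\begin{corollary}\label{IGP}
From a finite group $G$ one can compute a sentence $\sigma_G$ in the language of rings such that
$$\C(t)\models\sigma_G\iff G\mbox{ is the Galois group of a totally real extension of }\Q.$$
Every finite group is a Galois group over $\Q$ if and only if all $\sigma_G$ hold in $\C(t)$. If $\C(t)$ is decidable, then there is an algorithm deciding which finite groups have totally real realizations over $\Q$. The same is true with any $K$ in place of $\C(t)$.
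\end{corollary}

Embedding problems are covered as well. For each epimorphism $G\to H$ of finite groups, one sentence about $\cS$ says that every totally real realization of $H$ extends to one of $G$. The translation of sentences also applies to function fields in one variable over real closed fields, since adjoining $\sqrt{-1}$ reduces them to our case.

Here is the closest earlier work.
\begin{itemize}
\item Koenigsmann's conjecture is known in positive characteristic \cite{ES}, for rational function fields over formally real fields \cite{RR}, and for function fields of dimension at least $2$ over $\C$ \cite{KR,Ei}, among other cases. None of these results covers $K$.
\item The set of $j$-invariants of elliptic curves with complex multiplication is definable in $\C(t)$. Pheidas publicized the proposal to derive undecidability from this. Scanlon \cite{Sc} showed that $\C$ with a predicate for this set is in fact stable and decidable.
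\item Dembner and Franklin \cite{DF} recently proved that $\C(t)$ has the strict order property (see also \cite{CFTY}). They show that the action of isogenies of elliptic curves on torsion points of a fixed order is definable. Our Proposition~\ref{rank} extends their idea to abelian varieties of any dimension.
\end{itemize}

We do not prove that $\C(t)$ is undecidable. If the inverse Galois problem has the expected answer, the algorithm in Corollary~\ref{IGP} exists for a trivial reason. What we obtain is a lower bound: a decision procedure for $\C(t)$ would settle every first-order question about the finite quotients of $\Gal(\Qt/\Q)$. So a negative answer to the following question would prove the conjecture for every $K$ at once.

\begin{question}
Is the theory of $\cS$ decidable?
\end{question}

The idea of the proof is to represent a totally real field $F$ by an abelian variety $A(F)$ with complex multiplication by $F(i)$, of signature $([F:\Q]-1,1)$ over $\Q(i)$. For fixed degree, all these varieties occur, up to isogeny and an elliptic factor, in one algebraic family. In this signature, exterior powers over $\Q(i)$ again give abelian varieties, a phenomenon that goes back to Satake \cite{Sa}. It turns out that $F\subseteq F'$ exactly when $A(F)$ occurs in an exterior power of $A(F')$, and $K$ can detect this.

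Section 1 collects the tools and shows that ranks of groups of homomorphisms are definable. Theorem~\ref{T1} is proved in Section 2, and Theorem~\ref{T2} and its corollary in Section 3.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Some tools from geometry and field arithmetic}

We fix embeddings of $\Qb$ into $\C$ and into $k$. Varieties are irreducible and quasi-projective, and abelian schemes come with a projective embedding over their base.

For abelian varieties $A,B$ over an algebraically closed field, let $\rk(A,B)$ be the rank of $\Hom(A,B)$. It is symmetric, additive on products, and invariant under isogeny and under extension of the algebraically closed base field. We write $A\sim B$ for isogeny. Over $\C$, the space $H_1(A,\R)$ carries a complex structure $J$, and $\Hom(A,B)\otimes\Q$ consists of the linear maps $H_1(A,\Q)\to H_1(B,\Q)$ that commute with $J$.

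\begin{fact}\label{ball}{\em (\cite{BB}, \cite[4.4.3]{De})}\\
The quotient of a complex ball by a torsion-free arithmetic group is a smooth quasi-projective variety. Over a smooth complex variety, $H_1$ is an equivalence between abelian schemes and polarizable integral variations of Hodge structure of type $\{(-1,0),(0,-1)\}$.
\end{fact}

\begin{fact}\label{fixed}{\em (The theorem of the fixed part, \cite[Theorem 7.22]{Sch})}\\
For a polarizable rational variation of Hodge structure on a smooth complex variety, the monodromy invariants form a Hodge substructure of every fibre.
\end{fact}

\begin{fact}\label{top}{\em (\cite[Corollaire 5.1]{V}, \cite[Chapter 5]{BPR})}\\
A dominant morphism of complex varieties is topologically locally trivial over a dense Zariski open subset of the target. A compact semialgebraic set defined over the real algebraic numbers can be triangulated by an algorithm, compatibly with finitely many given semialgebraic subsets defined over that field.
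\end{fact}

\begin{fact}\label{CM}{\em (\cite{Sh}, \cite{La})}\\
A polarized complex abelian variety with complex multiplication can be defined over $\Qb$. Two non-degenerate Hermitian forms over $\Q(i)$ are isometric if they have the same signature and the same determinant modulo norms.
\end{fact}

\begin{fact}\label{HIT}{\em (Hilbert irreducibility with real approximation, \cite[Chapter 9]{Lang})}\\
For every number field $M$ and every $m$, some polynomial in $\Q[X]$ of degree $m$ has $m$ real roots and has Galois group $\Sym(m)$ over $M$.
\end{fact}

The following proposition is the only place where the field $K$ is used.

\begin{proposition}\label{rank}
Let $\cA\to S$ and $\mathcal B\to T$ be abelian schemes of positive relative dimension over $k$-varieties. For every $r$, the set
$$\{(s,t)\in S(k)\times T(k)\mid \rk(\cA_s,\mathcal B_t)=r\}$$
is definable in $K$. The formula can be computed from $r$, the genus of $K$ and the equations of the two families. Its only parameters are the coefficients of these equations.
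\end{proposition}

\noindent{\em Proof:}
Let $C$ be the smooth projective curve with function field $K$. If $(q-1)(q-2)/2$ exceeds the genus of $C$, then $\exists y\,(x^q+y^q=1)$ defines $k$ in $K$.

Write $A=\cA_s$ and $B=\mathcal B_t$. The dimension $a$ of $A$ and its degree $\delta$ in the given embedding do not depend on $s$. Fix a prime $p\nmid\delta$ and put $\Delta=\delta p^{2a}$.

A {\em test} consists of a field extension $L/K$ of degree at most $\Delta$, a point $\xi\in A(L)$, and $K$-automorphisms $\sigma_\tau$ of $L$, for $\tau\in A[p]$, with $\sigma_\tau\xi=\xi+\tau$. A homomorphism $f:A[p]\to B[p]$ {\em passes} the test if there is $\eta\in B(L)$ with
$$\sigma_\tau\eta=\eta+f(\tau)\qquad\mbox{for all }\tau\in A[p].$$
Extensions of bounded degree are described by structure constants, their automorphisms by matrices, and $f$ by its values on a basis. So passing all tests is a first-order condition, uniformly in $(s,t)$.

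We claim that $f$ passes all tests if and only if it is the restriction of some $\psi\in\Hom(A,B)$. This proves the proposition: $\Hom(A,B)/p$ embeds into $\Hom(A[p],B[p])$, so there are exactly $p^{\rk(A,B)}$ restrictions.

The restriction of $\psi$ passes every test, with $\eta=\psi(\xi)$. For the converse we construct one suitable test. All data descend to a subfield of $\C$, so we may use topology.

Let $\iota:Y\to A$ be a smooth irreducible curve cut out by $a-1$ hyperplanes. Let $\ell$ be the hyperplane class, of type $(d_1,\ldots,d_a)$, so that $\delta=a!\,d_1\cdots d_a$. The homomorphism $\mu=\iota_*\iota^*:A^\vee\to\Jac Y\to A$ corresponds to the form
$$(v,w)\longmapsto\int_Y v\wedge w=\int_A v\wedge w\wedge\ell^{a-1}$$
on $H^1(A,\Z)$. In a symplectic basis for $\ell$ this form is block diagonal, with entries $\pm(a-1)!\prod_{j\ne l}d_j$. These divide $\delta$, so $\mu$ is an isogeny of degree prime to $p$. In particular $\iota_*$ is surjective on homology modulo $p$, and $\widetilde Y=[p]^{-1}(Y)$ is connected.

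A ratio of coordinates gives a map $Y\to\mathbb P^1$ of degree at most $\delta$. The composite $\widetilde Y\to Y\to\mathbb P^1$ has degree at most $\Delta$. By Riemann--Roch there is a map $u:C\to\mathbb P^1$ of degree prime to $p$. After composing $u$ with an automorphism of $\mathbb P^1$, we may assume that it has no branch point in common with $\widetilde Y\to\mathbb P^1$. Since $\mathbb P^1$ is simply connected, the curves
$$X=C\times_{\mathbb P^1}Y,\qquad \widetilde X=C\times_{\mathbb P^1}\widetilde Y$$
are then smooth and irreducible. Our test consists of $L=k(\widetilde X)$, the point $\xi:\widetilde X\to\widetilde Y\subseteq A$, and the automorphisms induced by translating $\widetilde Y$ by $A[p]$.

Suppose $f$ passes this test, with witness $\eta$. Then $p\eta$ is invariant under all $\sigma_\tau$, so it is a morphism $\phi:X\to B$. Let $\alpha$ be the composite $X\to Y\to A$. The covering $\widetilde X\to X$ is the pull-back of $[p]:A\to A$ along $\alpha$. The map $\eta$ identifies its push-out along $f$ with the pull-back of $[p]:B\to B$ along $\phi$. Comparing monodromies gives
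$$\phi_*=f\circ\alpha_*\qquad\mbox{on }(\Jac X)[p]=H_1(X,\mathbb F_p).$$
Now $\alpha_*\alpha^*=(\deg u)\mu$ has degree prime to $p$. So there is $\beta:A\to\Jac X$ with $\alpha_*\beta=[e]$ and $p\nmid e$. The homomorphism $\phi_*\beta:A\to B$ restricts to $ef$ on $A[p]$, and a multiple of it restricts to $f$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem 1}

A {\em Gaussian structure} is a finite-dimensional $\Q(i)$-vector space $U$ together with a decomposition of the complex vector space
$$U_\R:=U\otimes_\Q\R=U\otimes_{\Q(i)}\C$$
as $U^+\oplus U^-$. Its {\em signature} is $(\dim U^+,\dim U^-)$. Let $J$ act by $\pm i$ on $U^\pm$. This makes $U$ a rational Hodge structure of weight $-1$, in which $w\in\C^\times$ acts by $w$ on $U^+$ and by $\bar w$ on $U^-$.

If $\Z[i]$ acts on a complex abelian variety, its $H_1$ is a Gaussian structure. Let $E$ be the elliptic curve $y^2=x^3-x$, with the action of signature $(1,0)$.

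Suppose $V^-$ is a line. For $j\ge1$ we make $\bigwedge^jV$, taken over $\Q(i)$, into a Gaussian structure by
$$\textstyle(\bigwedge^jV)^+=\bigwedge^jV^+,\qquad(\bigwedge^jV)^-=V^-\wedge\bigwedge^{j-1}V^+ .$$
This is the usual exterior power of the Hodge structure $V$, tensored over $\Q(i)$ with $j-1$ copies of the dual of $H_1(E,\Q)$. So the construction takes polarizable variations to polarizable variations.

For $n\ge2$, an {\em $n$-family} is a smooth $n$-dimensional variety $Z$ over $\Qb$, together with abelian schemes $\cA=\cA_1,\cA_2,\ldots,\cA_n$ over $Z$ carrying actions of $\Z[i]$, such that:
\begin{itemize}
\item[(a)] the fibres of $\cA$ have signature $(n,1)$, and the induced map from $Z$ to the moduli space of polarized abelian varieties has finite fibres;
\item[(b)] for each $j$, the $\Q(i)$-local system $H_1(\cA_j,\Q)$ on $Z(\C)$ is isomorphic to $\bigwedge^jH_1(\cA,\Q)$ and has endomorphism ring $\Q(i)$.
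\end{itemize}
Condition (b) is purely topological. This is what lets us descend such families to $\Qb$ and recognize them by an algorithm.

\begin{lemma}\label{exist}
For every $n\ge2$ there is an $n$-family, and one can be computed from $n$.
\end{lemma}

\noindent{\em Proof:}
We first work over $\C$. Give $V=\Q(i)^{n+1}$ the Hermitian form $h=\langle1,\ldots,1,-1\rangle$, and let $\mathbb B$ be the ball of negative lines in $V_\R$. For $x\in\mathbb B$ put $V^-=x$ and $V^+=x^\perp$. This is the standard holomorphic variation of Hodge structure on $\mathbb B$.

Let $\Gamma$ be the principal congruence subgroup of level $3$ in ${\rm SU}(h,\Z[i])$. It is torsion-free. The form $\bigwedge^jh$ is positive on $(\bigwedge^jV)^+$ and negative on its orthogonal complement $(\bigwedge^jV)^-$, so its imaginary part is a polarization, up to sign. By Fact~\ref{ball}, the lattices $\bigwedge^j\Z[i]^{n+1}$ define abelian schemes with $\Z[i]$-action over $Z=\Gamma\backslash\mathbb B$.

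The point $x$ is determined by $J$. So the map to the moduli space has countable, hence finite, fibres, which gives (a). By Borel's density theorem \cite{Bo}, $\Gamma$ is Zariski dense in ${\rm SL}(V_\R)$. Thus each $\bigwedge^jV_\R$ is irreducible under $\Gamma$, which gives (b).

Spread these data out over a $\Qb$-variety $T$. After shrinking $T$, all fibres are smooth varieties of dimension $n$ satisfying (a). By Fact~\ref{top} we may also assume that they form a topologically locally trivial family, so they all satisfy (b). The fibre over any point of $T(\Qb)$ is an $n$-family.

To compute one, enumerate all candidate equations over $\Qb$ and check the definition. Everything except (b) can be decided by elimination theory. For (a), note that the graph of an isomorphism of polarized abelian varieties has known degree.

For (b), use triangulation to find finitely many semialgebraic loops generating $\pi_1(Z(\C))$. Pull $\cA_j(\C)$ back along each loop, viewed as a map from $[0,1]$, and triangulate the result compatibly with the two end fibres. Simplicial homology then gives the monodromy matrices. Triangulating the graph of $i$ on the base fibre gives the action of $i$. Now (b) is a question of linear algebra over $\Q(i)$. \qed

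\begin{lemma}\label{hodge}
In an $n$-family, $H_1(\cA_{j,z},\Q)\cong\bigwedge^jH_1(\cA_z,\Q)$ as Gaussian structures, for all $z\in Z(\C)$ and $1\le j\le n$.
\end{lemma}

\noindent{\em Proof:}
By (b), the $\Q(i)$-linear maps between the two local systems form a line $\Q(i)f$, with $f$ an isomorphism. By Fact~\ref{fixed} this line is a Hodge substructure, of weight $0$. The action of $w\in\C^\times$ on $\C f$ is complex linear, so it is multiplication by $(w/\bar w)^q$ for some integer $q$.

Thus $f$ takes the characters $w$ and $\bar w$ of the source to the characters $w(w/\bar w)^q$ and $\bar w(w/\bar w)^q$ of the target. Both occur in the source, since $1\le j\le n$. Only $w$ and $\bar w$ can occur in the target. Hence $q=0$. \qed
\medskip

For each $n\geq 2$ let $Z_n$ be the base of the $n$-family found by the algorithm. For $z\in Z_n$ write
$$A_z=\cA_z,\qquad B_z=\cA_{1,z}\times\cdots\times\cA_{n,z}.$$

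Let $F\subseteq\Qt$ be a number field, with inclusion $\tau_0:F\to\R$. We have $F(i)\otimes_\Q\R=\bigoplus_{\tau:F\to\R}\C_\tau$. Let $W(F)$ be the Gaussian structure on $F(i)$ with minus part $\C_{\tau_0}$ and plus part the sum of the other factors. It is the homology of an abelian variety $A(F)$ with complex multiplication by $F(i)$, unique up to isogeny. Call $z\in Z_n(\C)$ {\em special with field $F$} if $[F:\Q]=n$ and
$$H_1(A_z,\Q)\cong W(F)\oplus H_1(E,\Q)$$
as Gaussian structures. By Fact~\ref{CM} and (a), special points lie in $Z_n(\Qb)$.

The structure $W(F)$ is simple, meaning that it has no proper non-zero $J$-stable $\Q(i)$-subspace. Indeed, let $W_0$ be the smallest $\Q(i)$-subspace whose complexification contains $\C_{\tau_0}$. It is stable under $F(i)^\times$, so it is everything. If $W(F)$ were a non-trivial direct sum, one summand would contain $W_0$; and polarizable structures are semisimple. Isotypic components are stable under $i$, so $A(F)$ is isogenous to a power of a simple abelian variety.

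\begin{lemma}\label{special}
Every $F\subseteq\Qt$ of degree $n$ is the field of a special point of $Z_n$. A point $z\in Z_n(\C)$ is special if and only if
$$\rk(E,A_z)=2\qquad\mbox{and}\qquad\rk(A_z,A_z)=\begin{cases}10&\mbox{if }n=2,\\ 2n+2&\mbox{if }n\ge3.\end{cases}$$
\end{lemma}

\noindent{\em Proof:}
Add to a polarization of $\cA$ its pull-back by $i$. This gives a monodromy-invariant Riemann form $\psi$ on $V=H_1(A_z,\Q)$ that is invariant under $i$. The Hermitian form $h$ with $h(v,v)=\psi(v,iv)$ is positive on $V^+$ and negative on $V^-$, and these spaces are orthogonal.

{\em Existence.} The line $V^-$ defines a holomorphic period map from the universal cover of $Z_n(\C)$ to the $n$-dimensional ball of negative lines of $h$. By (a) its fibres are discrete, so its image is open.

Choose $\xi\in F$ negative at $\tau_0$ and positive at the other embeddings. The form ${\rm Tr}_{F(i)/\Q(i)}(\xi v\bar w)$ on $F(i)$ has signature $(n-1,1)$, and the lines $\C_\tau$ are mutually orthogonal. Its determinant is negative, as is that of $h$. By Fact~\ref{CM}, there is a rational $c>0$ with $(V,h)\cong F(i)\perp\langle c\rangle$.

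Let $x$ be the image of $\C_{\tau_0}$. The rational points of the unitary group of $h$ are dense in its real points, by the Cayley transform, and the real points act transitively on the ball. So some rational translate of $x$ is a period. The corresponding point is special with field $F$.

{\em The criterion.} Let $z$ be arbitrary. Let $W$ be the smallest $\Q(i)$-subspace of $V$ with $V^-\subseteq W_\R$, and put $d=\dim W$. As $W_\R$ contains a negative line, $V=W\oplus W^\perp$, and $J=i$ on $W^\perp_\R$. Thus
$$A_z\sim A_W\times E^{n+1-d},$$
where $A_W$ has homology $W$.

The structure $W$ is simple. For if $W'\subsetneq W$ is a $J$-stable $\Q(i)$-subspace, then $W'_\R\subseteq V^+$. So $W\subseteq W'^\perp$ by minimality, and $W'=0$.

Let $D$ be the division ring of $\Q(i)$-linear endomorphisms of $W$ that commute with $J$. Its action on the line $V^-$ embeds it into $\C$, so it is a field. We identify it with its image. It is stable under the adjoint $*$ of $h$, and it acts by normal operators on the definite spaces $W^\pm$. Therefore $*$ is complex conjugation under every embedding of $D$, and $D=F(i)$ with $F\subseteq\Qt$.

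The degree $[F:\Q]$ divides $d$, and if they are equal then $W\cong W(F)$. Conversely, for a special point we have $W=W(F)$, by the discussion before the lemma. So $z$ is special if and only if $d=[D:\Q(i)]=n$.

A $\Q$-linear map of Gaussian structures commuting with $J$ is the sum of a $\Q(i)$-linear and a $\Q(i)$-antilinear one, each commuting with $J$. Between simple structures, each of these is zero or bijective. An antilinear one interchanges the plus and minus parts.

It follows that $\rk(E,A_W)=0$ if $d\ge2$, while $A_W\sim E$ if $d=1$. So $\rk(E,A_z)=2$ if and only if $d=n$. Assume this. Then $\rk(A_z,A_z)=\rk(A_W,A_W)+2$.

If $n\ge3$, the signature $(n-1,1)$ allows no antilinear bijection. So $\rk(A_W,A_W)=[D:\Q]$, which equals $2n$ exactly when $z$ is special.

If $n=2$, the antilinear maps form a $D$-space of dimension at most $1$. So $\rk(A_W,A_W)\le4$ unless $z$ is special. If $z$ is special with field $\Q(\sqrt b)$, then $J$ acts on $W_\R$ as a real multiple of the element $i\sqrt b\in D$. Hence $\End(A_W)\otimes\Q$ is the ring of $2\times2$ matrices over $\Q(\sqrt{-b})$, of dimension $8$. \qed

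\begin{lemma}\label{incl}
Let $z\in Z_n$ and $z'\in Z_{n'}$ be special with fields $F$ and $F'$. Then
$$F\subseteq F'\iff\rk(A_z,B_{z'})>\rk(E,B_{z'}).$$
In particular, a special point determines its field.
\end{lemma}

\noindent{\em Proof:}
Since $A_z\sim A(F)\times E$, the right-hand side says that $\rk(A(F),B_{z'})>0$. Put $V'=H_1(A_{z'},\Q)=W(F')\oplus H_1(E,\Q)$.

`$\Rightarrow$': Let $r=[F':F]\le n'$, and consider the natural surjection
$$\textstyle\bigwedge^r_{\Q(i)}W(F')\longrightarrow\bigwedge^r_{F(i)}W(F').$$
Its target is a line over $F(i)$, which we identify with $W(F)$.

The complexification of the source has a basis of vectors $e_I$, indexed by the sets $I$ of $r$ real embeddings of $F'$. The vector $e_I$ maps to $0$ unless $I$ is the set of all extensions of one embedding $\tau$ of $F$. In that case its image spans $\C_\tau$. The vector $e_I$ lies in the minus part if and only if $I$ contains the inclusion $F'\to\R$. For the set of extensions of $\tau$, this means $\tau=\tau_0$.

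So the surjection commutes with $J$. Its source is a direct summand of $\bigwedge^rV'$. By Lemma~\ref{hodge} there is a non-zero homomorphism $\cA_{r,z'}\to A(F)$.

`$\Leftarrow$': For a complex abelian variety $A$, let $\Phi(A)\subseteq\R$ be the field generated by the matrix entries of $J$ in a basis of $H_1(A,\Q)$. This is a real counterpart of the reflex field of \cite{Sh}. It depends only on the isogeny class, and $\Phi(A\times B)=\Phi(A)\Phi(B)$. Since $A(F)$ has only one simple isogeny factor up to multiplicity, $\rk(A(F),B_{z'})>0$ implies
$$\Phi(A(F))\subseteq\Phi(B_{z'}).$$

In any Gaussian structure $J=i(1-2\varepsilon)$, where $\varepsilon$ is the projection onto the minus part. On $W(F)$, this projection is multiplication by the idempotent
$$\sum_l b_l\otimes b_l^\vee\in F\otimes_\Q\R,$$
where $(b_l)$ and $(b_l^\vee)$ are bases of $F$ dual under the trace form. The $b_l^\vee$ span $F$, so $\Phi(A(F))=F$.

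For the same reason, the projection $\varepsilon$ of $V'$ has entries in $F'$. Since $V'^-$ is a line, the projection onto the minus part of $\bigwedge^jV'$ is the derivation induced by $\varepsilon$. It too has entries in $F'$. By Lemma~\ref{hodge}, $\Phi(B_{z'})\subseteq F'$. Hence $F\subseteq F'$. \qed
\medskip

To prove Theorem~\ref{T1}, interpret the first sort of $\cN$ as a point. For $n\ge2$, consider the points $z\in Z_n(k)$ that satisfy the rank conditions of Lemma~\ref{special}. The algebraic closure of $\Qb(z)$ embeds into $\C$ over $\Qb$, and ranks are unchanged by this embedding. So these points are exactly the special points of $Z_n(\Qb)$.

By Proposition~\ref{rank} they form a definable set, and by Lemma~\ref{special} this set maps onto the $n$-th sort of $\cN$. By Lemma~\ref{incl}, the pull-backs of inclusion and of equality are definable. Here only finitely many values of each rank are possible, since $\rk(A,B)\le4\dim A\dim B$. All formulas are computable by Lemma~\ref{exist} and Proposition~\ref{rank}.

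It remains to remove the parameters from sentences. A sentence $\sigma$ about $\cN$ involves finitely many $n$-families. It therefore translates into a sentence $\varphi(\theta)$, where $\theta\in\Qb$ generates a field containing all their coefficients.

If $\theta'$ is conjugate to $\theta$, then by Proposition~\ref{rank} the sentence $\varphi(\theta')$ makes the same assertion about the conjugate families. This assertion concerns only $k$-points and ranks of groups of homomorphisms. An automorphism of $k$ taking $\theta$ to $\theta'$ preserves such assertions. So we may take for $\sigma^*$ the sentence $\exists x\,(P(x)=0\wedge\varphi(x))$, where $P\in\Z[X]$ is the minimal polynomial of $\theta$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem 2}

By Theorem~\ref{T1} it suffices to interpret $\cS$ in $\cN$, without parameters and by computable formulas. In this section all fields are totally real number fields. On fields of bounded degree, composita, intersections and degrees are definable in $\cN$.

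The lattice of subfields of one Galois extension does not in general determine its group. We therefore compare the extension with auxiliary extensions having symmetric group. The use of graphs of homomorphisms for such a purpose is classical in the theory of subgroup lattices \cite{Schmidt}.

A {\em frame} of size $m\ge3$ is a tuple $P=(P_1,\ldots,P_m)$ of fields of degree $m$ such that
$$[P_aP_b:\Q]=m(m-1)\ \mbox{ for }a\ne b,\qquad[N:\Q]=m!\ \mbox{ for }N=P_1\cdots P_m .$$
We always write $N,N',\ldots$ for the composita of frames $P,P',\ldots$.

The $P_a$-algebra $P_a\otimes_\Q P_b$ has a factor of degree $m-1$, hence one of degree $1$. So the $P_a$ are $m$ distinct conjugate fields, and $N$ is their Galois closure. The action on them identifies $\Gal(N/\Q)$ with $\Sym(m)$, and $P_a$ is the fixed field of the stabilizer of $a$. By Fact~\ref{HIT}, for every $M$ there are frames of every size with $N\cap M=\Q$.

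\begin{lemma}\label{name}
Let $P,P'$ be frames of sizes $m,m'$ with $N\cap N'=\Q$. For each $\pi\in\Sym(m)\times\Sym(m')$, the fixed field of $\pi$ in $NN'$ is defined from $P,P'$ by a formula computable from $\pi$. The same holds for a single frame.
\end{lemma}

\noindent{\em Proof:}
Let $\Pi$ be the Galois group, acting on the members of the frames. By Galois theory, formulas can refer to subgroups of $\Pi$, to their orders and inclusions, and to the stabilizer of each point. We have to single out $\langle\pi\rangle$, and may assume $\pi\ne1$.

For a transposition, $\langle\pi\rangle$ is the intersection of the stabilizers of the points it fixes.

Suppose $\pi$ is a product of disjoint transpositions $t_1,\ldots,t_r$. Then $\langle\pi\rangle$ is the only subgroup of order $2$ of $\langle t_1,\ldots,t_r\rangle$ that fixes none of the points moved by $\pi$.

If $\pi$ has order at least $3$, write $\pi=st$ with distinct involutions $s,t\in\Pi$. Then $\langle\pi\rangle$ is the only subgroup of index $2$ of the dihedral group $\langle s,t\rangle$ that contains neither $s$ nor $t$. \qed
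\medskip

Let $M$ have degree $n$, and let $P$ be a frame of size $m=\max(n,3)$. A {\em diagonal} for $(M,P)$ is a field $D\subseteq MN$ with
$$DM=DN=MN,\qquad[MN:D]=n.$$

\begin{lemma}\label{diag}
Let $\widetilde M$ be the Galois closure of $M$, and suppose $N\cap\widetilde M=\Q$. A diagonal exists if and only if $M$ is Galois over $\Q$. In that case the diagonals are exactly the fixed fields of the graphs of the embeddings $\theta:\Gal(M/\Q)\to\Sym(m)$.
\end{lemma}

\noindent{\em Proof:}
Put $G=\Gal(\widetilde M/\Q)$ and $H=\Gal(\widetilde M/M)$, so that $\Gal(\widetilde MN/\Q)=G\times\Sym(m)$. Let $U$ be the subgroup fixing a field $D\subseteq MN$. The conditions for a diagonal read
$$U\cap(H\times\Sym(m))=U\cap(G\times1)=H\times1,\qquad|U|=|G| .$$
They imply that $U$ projects bijectively onto $G$. So $U$ is the graph of a homomorphism $G\to\Sym(m)$, whose kernel is $H$. Thus $H$ is normal, and $M=\widetilde M$.

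Conversely, if $M$ is Galois then $G$ embeds into $\Sym(m)$, and the graph of any embedding satisfies the conditions. \qed
\medskip

Consequently, $M$ is Galois over $\Q$ if and only if, for every $M'$ of degree at most $n!$, there are a frame $P$ with $N\cap M'=\Q$ and a diagonal for $(M,P)$. For sufficiency take $M'=\widetilde M$. For necessity choose $N$ with $N\cap MM'=\Q$. So being Galois is definable in $\cN$.

A {\em code} is a tuple $c=(M,P,D,\gamma)$ in which
\begin{itemize}
\item $M$ is Galois over $\Q$, of degree $n$;
\item $P$ is a frame of size $m=\max(n,3)$ with $N\cap M=\Q$;
\item $D$ is a diagonal for $(M,P)$, belonging to an embedding $\theta$;
\item $\gamma\in\Sym(m)$ lies in the image of $\theta$.
\end{itemize}
The last condition says that $\gamma$ fixes $D\cap N$ pointwise. By Lemma~\ref{name}, the codes of bounded degree form a finite disjoint union of definable sets, indexed by $n$ and $\gamma$. The code $c$ represents the element $(M,g)$ of $\cS$ with $g=\theta^{-1}(\gamma)$. Every element of $\cS$ has a code, and the frame can be chosen disjoint from any given number field.

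Let $c,c'$ be codes for $(M,g),(M',g')$ with $M'\subseteq M$. Call them {\em independent} if $N'\cap MN=\Q$. In that case
$$\Gal(MNN'/\Q)=\Gal(M/\Q)\times\Sym(m)\times\Sym(m'),$$
and $DD'$ is the fixed field of the subgroup of all $(x,\theta(x),\theta'(x|_{M'}))$ with $x\in\Gal(M/\Q)$. The automorphisms of $NN'$ fixing $DD'\cap NN'$ are therefore the pairs $(\theta(x),\theta'(x|_{M'}))$. As $\theta$ and $\theta'$ are injective,
\begin{equation}\label{compare}
g|_{M'}=g'\iff(\gamma,\gamma')\mbox{ fixes }DD'\cap NN'\mbox{ pointwise}.
\end{equation}
By Lemma~\ref{name}, the right-hand side is definable.

We can now define the whole of $\cS$.
\begin{itemize}
\item Two codes represent the same element if and only if they have the same field $M$ and some third code over $M$ is independent of each and agrees with each in the sense of (\ref{compare}). Call such codes equivalent.
\item Inclusion of the underlying fields is a relation of $\cN$.
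\item For arbitrary codes with $M'\subseteq M$, we have $g|_{M'}=g'$ if and only if they are equivalent to an independent pair of codes satisfying (\ref{compare}).
\item For three codes over $M$, we have $g_1g_2=g_3$ if and only if they are equivalent to codes $(M,P,D,\gamma_l)$, $l=1,2,3$, with common $P$ and $D$ and with $\gamma_1\gamma_2=\gamma_3$.
\end{itemize}
All quantifiers range over fields of computably bounded degree. This proves Theorem~\ref{T2}. \qed
\medskip

\noindent{\em Proof of Corollary~\ref{IGP}:}
One sentence about $\cS$ says that, for some $M$ of degree at most $|G|$, there are $|G|$ distinct elements $(M,g)$ with the multiplication table of $G$. Let $\sigma_G$ be its translation. This gives the first and third assertions.

The second follows from an observation of Serre (see \cite{KM}): if all finite groups are Galois groups over $\Q$, then all have totally real realizations. We include a proof.

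Write $G=\mathcal F/R$ with $\mathcal F$ free of finite rank. Let $R^2$ be the subgroup generated by the squares in $R$, and put $\widetilde G=\mathcal F/R^2$. This is a finite group. Suppose $x\in\mathcal F$ maps to an involution of $G$. The group $\langle R,x\rangle$ is free, so its quotient map onto $\langle R,x\rangle/R\cong\Z/2$ lifts to $\Z/4$. The lift kills $R^2$ but not $x^2$. Hence every involution of $\widetilde G$ maps to $1$ in $G$.

In a realization of $\widetilde G$ over $\Q$, every complex conjugation therefore acts trivially on the subextension with group $G$. That subextension is totally real. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
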